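\documentclass[10pt, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,url}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}[theorem]
\newcommand{\inn}{\operatorname{in}}
\newcommand{\cQ}{\mathcal{Q}}

\title[Reed's conjecture up to a logarithmic error]{Reed's conjecture up to a logarithmic error\\ for graphs with large cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Reed (1998) conjectured that every graph $G$ with maximum degree $\Delta$ and clique number $\omega$ satisfies $\chi(G)\le\lceil(\Delta+1+\omega)/2\rceil$. The corresponding bound on the fractional chromatic number has long been known. We prove that
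\[\chi(G)\le \frac{\Delta+1+\omega}{2}+O\left(\left(\frac{\Delta}{\omega}\right)^2\log\Delta\right).\]
In particular, the conjecture holds up to an additive error of $O(\log\Delta)$ whenever $\omega$ is at least a constant fraction of $\Delta$. We prove a bound of the same form for King's local strengthening of the conjecture.

The proof starts from a partial coloring with as few uncolored vertices as possible. We show that these vertices can be moved to many different places along recoloring paths that share a small forest. An alternating-tree argument then spreads them out until few new colors suffice to color them.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main results}

A graph $G$ with maximum degree $\Delta$ and clique number $\omega$ satisfies
\[\omega\le\chi_f(G)\le\chi(G)\le\Delta+1,\]
where $\chi_f$ is the fractional chromatic number. A central problem in graph coloring, going back to Brooks~\cite{Brooks}, is to determine how far the last bound drops when $\omega$ is smaller than $\Delta+1$.

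Much is known when the cliques are small. Johansson~\cite{Johansson} proved that $\chi(G)=O(\Delta/\log\Delta)$ for triangle-free graphs, and a recent preprint~\cite{OpenAI} extends this to every fixed $\omega$. Our starting point is the work of Dhawan~\cite{Dhawan}, who proved that $\chi_f(G)=O(d\log(2r)/\log d)$ for $d$-degenerate graphs with $r$-colorable neighborhoods. A bound of this shape saves at most a constant factor once the cliques have polynomial size, and it concerns only fractional colorings. In this paper we consider ordinary colorings of graphs with large cliques. Here the expected answer is the following.

\begin{conjecture}[Reed~\cite{Reed}]\label{conj: reed}
Every graph $G$ with maximum degree $\Delta$ and clique number $\omega$ satisfies
\[\chi(G)\le\left\lceil\frac{\Delta+1+\omega}{2}\right\rceil.\]
\end{conjecture}

The bound would be sharp. For instance, replacing each vertex of a $5$-cycle by a clique of size $s$ gives a graph with $\Delta=3s-1$, $\omega=2s$, and $\chi=\lceil 5s/2\rceil$.

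The inequality $\chi_f(G)\le(\Delta+1+\omega)/2$ is proved in the book of Molloy and Reed~\cite[Ch.~21]{MR}. It strengthens a bound of Fajtlowicz~\cite{Faj} on the independence number. Conjecture~\ref{conj: reed} itself holds for claw-free graphs~\cite{KR}. For large $\Delta$, it also holds when $\omega\ge(1-10^{-8})\Delta$~\cite{Reed} and when $\omega$ is at most a small power of $\Delta$~\cite{BKNP,DKPS}. For general graphs of large maximum degree, Reed~\cite{Reed} showed that $\chi(G)\le\lceil(1-\eta)(\Delta+1)+\eta\omega\rceil$ for some absolute constant $\eta>0$. The constant was improved by Bonamy, Perrett, and Postle~\cite{BPP}, by Delcourt and Postle~\cite{DP}, and by Hurley, de Joannis de Verclos, and Kang~\cite{HJK}, who reached $\eta=0.119$. These bounds exceed the conjectured one by a term linear in $\Delta$ whenever $\omega/\Delta$ is bounded away from $1$.

Our main result makes the error logarithmic for graphs whose clique number is linear in the maximum degree.

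\begin{theorem}\label{theo: main}
There is an absolute constant $C$ such that every graph $G$ with maximum degree $\Delta\ge2$ and clique number $\omega$ satisfies
\[\chi(G)\le\frac{\Delta+1+\omega}{2}+C\left(\frac{\Delta}{\omega}\right)^2\log\Delta.\]
\end{theorem}

Thus, for every fixed $\varepsilon>0$, Conjecture~\ref{conj: reed} holds up to an additive $O_\varepsilon(\log\Delta)$ for all graphs with $\omega\ge\varepsilon\Delta$. This range includes the extremal examples above, and there is no restriction on the number of vertices. We do not prove the exact conjecture; see \S\ref{section: concluding}.

\subsection{A local version}

Let $\omega(v)$ denote the size of a largest clique containing the vertex $v$. King~\cite{King} conjectured that $\Delta+\omega$ may be replaced by $\max_v(\deg(v)+\omega(v))$ in Conjecture~\ref{conj: reed}. The fractional form of this statement is due to McDiarmid (see~\cite{King}). Kelly and Postle~\cite{KP} proved a version with $\eta=1/330$ for large $\Delta$, provided that $\omega$ is not too close to $\Delta$. Our argument works in this local setting.

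\begin{theorem}\label{theo: local}
There is an absolute constant $C$ such that the following holds. Let $G$ be a graph with maximum degree $\Delta\ge2$, and let $w$ be an integer with $1\le w\le\Delta$. Then
\[\chi(G)\le\max_{v\in V(G)}\frac{\deg(v)+1+\max\{\omega(v),w\}}{2}+C\left(\frac{\Delta}{w}\right)^2\log\Delta.\]
\end{theorem}

Theorem~\ref{theo: main} follows by taking $w=\min\{\omega,\Delta\}$ and enlarging $C$. Taking $w=\lceil(\Delta^2\log\Delta)^{1/3}\rceil$ instead shows that, with no assumption on $\omega$, the conjectures of Reed and King hold up to an error of $o(\Delta)$.

\subsection{Notation and terminology}

Graphs are finite and simple, and $[n]=\{1,\dots,n\}$. We write $N(v)$ for the neighborhood of a vertex $v$. For a real function $f$ and a set $X$, we write $f(X)=\sum_{x\in X}f(x)$.

A \emph{partial $k$-coloring} $\phi$ of $G$ is a proper coloring of an induced subgraph with colors from $[k]$. The uncolored vertices are its \emph{holes}. We call $\phi$ \emph{optimal} if no partial $k$-coloring has fewer holes. When $\phi$ is clear from the context, $N_c(v)$ denotes the set of neighbors of $v$ with color $c$.

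\subsection{Proof overview}

Suppose for this discussion that $\omega$ is linear in $\Delta$. We take $k$ just above $(\Delta+\omega)/2$ and look for an optimal partial $k$-coloring whose holes induce a graph of chromatic number $O(\log\Delta)$.

\subsubsection*{Moving holes}
Draw an arc $x\to y$ if $y$ is the only neighbor of $x$ with the color of $y$. A hole sees all $k$ colors, so it has at least $2k-\deg(x)>\omega$ outgoing arcs. It can move along any of them by taking the color of the head. On the other hand, suppose that two holes can be moved to nonadjacent vertices having arcs to the same vertex $y$. Then both can take the color of $y$, contrary to optimality. So we expect every vertex to have more than $\omega$ arcs out and at most $\omega$ relevant arcs in. This should force the holes to reach many vertices.

These arcs are the \emph{lonely edges} of Rabern~\cite{Rabern}, and the adjacency statement is a form of his Lonely Path Lemma. The same count, for a single independent set, underlies the bounds in~\cite{Faj} and~\cite[Ch.~21]{MR}.

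\subsubsection*{Long paths}
The surplus of outgoing arcs is tiny, so the holes may have to travel very far. We cannot simply forbid a path from repeating a color, since each forbidden color may cost an arc at every vertex. Instead, we grow a sparse forest of mutually compatible recolorings, in which colors may repeat. We require distinct colors only on the last $O(\log\Delta)$ steps after leaving the forest.

There is a second obstacle. Two vertices of the same color may have arcs to $y$, and we may be unable to move holes to both. Hence $y$ may have more than $\omega$ relevant incoming arcs. We therefore count arcs with weights. If too much weight enters a vertex, then we find monochromatic sets receiving twice as much, four times as much, and so on, which soon contradicts the degree bound (Lemma~\ref{lemma: capacity}).

\subsubsection*{Spreading the holes}
Finally, we move holes to places with few other holes nearby. If all reachable places are crowded, then we first try to move the holes that crowd them. We organize this by the alternating-tree method of Haxell~\cite{Haxell95,Haxell01}. The paths waiting to be used must be protected from later recolorings. Since they share a small forest, this costs few arcs.

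\subsection*{Structure of the paper}
In \S\ref{section: moves}, we fix the parameters and describe the recoloring operations. In \S\ref{section: spreading}, we state the key proposition and deduce Theorem~\ref{theo: local}. We prove the proposition in \S\ref{section: forest}, and discuss the limits of the method in \S\ref{section: concluding}. The proof uses no external results.

\section{Partial colorings: moves and shifts}\label{section: moves}

Fix $G$, $\Delta$, and $w$ as in Theorem~\ref{theo: local}. Put $w_v=\max\{\omega(v),w\}$ and
\[\lambda=\frac{\Delta}{w},\qquad L=\lceil\log_2\Delta\rceil+2,\qquad k=\max_{v\in V(G)}\left\lceil\frac{\deg(v)+w_v+3}{2}\right\rceil,\qquad t=\lceil3\cdot10^6\lambda^2L\rceil.\]
It suffices to prove that $\chi(G)\le k+t$. If $w<400L$, then $t\ge18\Delta^2/L\ge\Delta+1$, and there is nothing to prove. We therefore assume that
\begin{equation}\label{eq: w large}
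w\ge400L.
\end{equation}
Note also that $L\ge3$ and $2^{L-1}\ge2\Delta$.

Let $\phi$ be a partial $k$-coloring. A \emph{move} at a vertex $x$ is a pair $(x,c)$, where $c\in[k]$ is not the current color of $x$. To \emph{perform} it is to give $x$ the color $c$. Two moves $(x,c)$ and $(x',c')$ \emph{clash} if $c=c'$ and $xx'\in E(G)$.

\begin{lemma}\label{lemma: recolor}
Consider a set of pairwise nonclashing moves at distinct vertices, and a set $Y$ of other vertices. Suppose that, for each of these moves $(x,c)$, every vertex of $N_c(x)$ is either moved or in $Y$. Then performing the moves and uncoloring $Y$ gives a partial $k$-coloring.
\end{lemma}

\begin{proof}
A monochromatic edge cannot have two unmoved ends, since $\phi$ is proper. It cannot have two moved ends, since the moves do not clash. The assumption on the sets $N_c(x)$ excludes the remaining case.
\end{proof}

There is an \emph{arc} $x\to y$ of \emph{color} $c$ if $N_c(x)=\{y\}$. We identify this arc with the move $(x,c)$. Its head $y$ is colored, while its tail $x$ may be a hole.

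An arc $x\to y$ of color $c$ \emph{obstructs} the moves $(z,c)$ with $z\in N(x)\cup N(y)$. Thus each arc obstructs at most $2\Delta$ moves. Among arcs, it obstructs exactly those that clash with it or have the same head.

A directed path of arcs is \emph{shiftable} if it starts at a hole and no two of its arcs clash. We allow paths of length zero. To \emph{shift} such a path is to perform all its arcs and uncolor its last vertex.

\begin{lemma}\label{lemma: shift}
Let $\phi$ be optimal, and let $P$ be a shiftable path from $h$ to $z$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{shift a} Shifting $P$ gives an optimal partial $k$-coloring. Its set of holes is obtained by replacing $h$ with $z$.
\item\label{shift b} If a move $(z,c)$ clashes with no arc of $P$, then $N_c(z)\ne\emptyset$.
\item\label{shift c} Let $P'$ be a shiftable path not starting at $h$, and suppose that no arc of $P'$ obstructs an arc of $P$. After $P$ is shifted, the vertices of $P'$ have the same colors as before, and $P'$ is still shiftable.
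\end{enumerate}
\end{lemma}

\begin{proof}
Part~\ref{shift a} follows from Lemma~\ref{lemma: recolor}. If~\ref{shift b} failed, then by the same lemma we could perform $(z,c)$ together with the arcs of $P$, leaving fewer holes.

In~\ref{shift c}, the two paths start at different holes and their arcs have different heads, so they are vertex-disjoint. Let $x\to y$ be an arc of $P'$ of color $c$. No arc of $P$ clashes with it, so no neighbor of $x$ receives the color $c$. Hence it remains an arc.
\end{proof}

\section{Spreading the holes: proof of Theorem~\ref{theo: local}}\label{section: spreading}

The following proposition is the main step. It says that any large set of holes can reach many vertices along paths that share a small set of arcs, even when many moves are forbidden.

\begin{proposition}\label{prop: forest}
Let $\phi$ be an optimal partial $k$-coloring, let $A$ be a set of at least $10^4\lambda L$ holes, and let $B$ be a set of at most $w|A|/8$ moves. Then there are a set $F$ of arcs and a set $Y$ of colored vertices with
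\[|F|\le\frac{|A|}{25\lambda}\qquad\text{and}\qquad|Y|\ge\frac{w|A|}{2\cdot10^4\lambda L}\]
such that each vertex of $Y$ is the end of a shiftable path that starts in $A$, uses no move of $B$, and has all arcs except the last in $F$.
\end{proposition}

We prove Proposition~\ref{prop: forest} in \S\ref{section: forest}. To apply it, we will thin out the set $Y$.

\begin{lemma}\label{lemma: sample}
Every $Y\subseteq V(G)$ has a subset $X$ with $|X|\ge L|Y|/(2\Delta)$ such that each vertex of $G$ has at most $6L$ neighbors in $X$.
\end{lemma}

\begin{proof}
Sample each vertex of $Y$ independently with probability $L/\Delta$. Discard a sampled vertex $x$ if some neighbor of $x$ has at least $6L$ sampled neighbors other than $x$. Given that $x$ is sampled, it is discarded with probability at most
\[\Delta\binom{\Delta}{6L}\left(\frac{L}{\Delta}\right)^{6L}\le\Delta\left(\frac e6\right)^{6L}\le\frac12.\]
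The remaining set satisfies the degree condition and has expected size at least $L|Y|/(2\Delta)$.
\end{proof}

Consider pairs $(\phi,Z)$ in which $\phi$ is an optimal partial $k$-coloring and $Z$ is a set of holes with $\chi(G[Z])\le t$. Call such a pair a \emph{state} if $|Z|$ is as large as possible over all pairs. If $Z$ contains all the holes in some state, then $\chi(G)\le k+t$ and we are done. We suppose otherwise and derive a contradiction. Note that, in any state, a hole outside $Z$ has at least $t$ neighbors in $Z$, since otherwise it could be added to $Z$.

Given a state and distinct vertices $x_0,\dots,x_m$, where $x_0$ is a hole outside $Z$, put
\[A_i=Z\cap\big(N(x_0)\cup\dots\cup N(x_i)\big).\]
Let $a_i$ be the largest power of $2$ that is at most $|A_i|$, so that $a_i>t/2$. An index $i\in[m]$ is \emph{opening} if $i=1$ or $a_{i-1}>a_{i-2}$. A \emph{tower} consists of these data together with a family $\cQ_i$ of shiftable paths for each opening index $i$, subject to the following conditions.
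\begin{enumerate}[label=\textup{(T\arabic*)},itemsep=3pt]
\item\label{T1} The family $\cQ_i$ consists of $\lceil25La_{i-1}/t\rceil$ paths with distinct ends. Every vertex is adjacent to at most $6L$ of these ends. The union of the paths has at most $a_{i-1}/(32\lambda)$ arcs.
\item\label{T2} Each path of $\cQ_i$ starts in $A_{i-1}$, and its end is adjacent to none of $x_0,\dots,x_{i-1}$.
\item\label{T3} If $i'<i$ are opening, then no path of $\cQ_i$ has the same start as a path of $\cQ_{i'}$, and no arc of $\cQ_i$ is obstructed by an arc of $\cQ_{i'}$.
\item\label{T4} For every $j\in[m]$, the vertex $x_j$ has fewer than $t/2$ neighbors in $A_{j-1}$, and it is the end of a path of $\cQ_i$ for some opening index $i\le j$.
\end{enumerate}
The \emph{signature} of a tower is the sequence $(s_0,\dots,s_m,\infty)$, where $s_i=|N(x_i)\cap Z|$. There is a tower with $m=0$, and there are only finitely many towers. We fix a tower whose signature is lexicographically smallest, over all states.

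\begin{lemma}\label{lemma: crowded}
We have $s_j\ge t$ for $0\le j\le m$.
\end{lemma}

\begin{proof}
We have already noted this for $j=0$. Suppose that $s_j<t$ for some $j\ge1$. By~\ref{T4}, there are an opening index $i\le j$ and a path $P\in\cQ_i$ ending at $x_j$. Let $h\in A_{i-1}$ be its start, and let $p\le i-1$ be the least index with $h\in N(x_p)$.

Shift $P$, and replace $h$ by $x_j$ in $Z$. This gives a state, by Lemma~\ref{lemma: shift}\ref{shift a} and because $x_j$ has fewer than $t$ neighbors in $Z$. By~\ref{T2} and the choice of $p$, the sets $A_0,\dots,A_{p-1}$ and the numbers $s_0,\dots,s_{p-1}$ are unchanged, while $s_p$ decreases by one. By~\ref{T3} and Lemma~\ref{lemma: shift}\ref{shift c}, all paths in the families with index at most $p$ keep their colors and remain shiftable. Hence $x_0,\dots,x_p$ and these families form a tower for the new state. Its signature is smaller, a contradiction.
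\end{proof}

Write $a=a_m$, so that $a\le|A_m|<2a$. Lemma~\ref{lemma: crowded} and~\ref{T4} give $|A_m|\ge(m+1)t/2$, and hence
\begin{equation}\label{eq: m}
m+1\le4a/t.
\end{equation}
We will extend the tower by one vertex. The index $m+1$ will be opening exactly when $m=0$ or $a_m>a_{m-1}$, and in that case we need a new family of paths.

\begin{lemma}\label{lemma: new family}
If $m=0$ or $a_m>a_{m-1}$, then there is a family $\cQ_{m+1}$ satisfying \ref{T1}--\ref{T3}.
\end{lemma}

\begin{proof}
The numbers $a_{i-1}$, for opening $i\le m$, are distinct powers of $2$ smaller than $a$. Their sum is therefore less than $a$. Also $|\cQ_i|\le26La_{i-1}/t$, since $La_{i-1}/t\ge1$. Thus the existing families have at most $26La/t\le a/2$ paths and at most $a/(32\lambda)$ arcs in total.

Choose $A\subseteq A_m$ of size $a/2$ containing no start of an existing path. Let $B$ be the set of moves obstructed by the existing arcs. Then
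\[|A|\ge\frac t4\ge10^4\lambda L\qquad\text{and}\qquad|B|\le\frac{2\Delta a}{32\lambda}=\frac{w|A|}{8}.\]
Proposition~\ref{prop: forest} gives $F$ and $Y$ with
\[|F|\le\frac{a}{50\lambda}\qquad\text{and}\qquad|Y|\ge\frac{\Delta a}{4\cdot10^4\lambda^2L}\ge\frac{75\Delta a}{t}.\]
By~\eqref{eq: m}, at least $71\Delta a/t$ vertices of $Y$ are adjacent to none of $x_0,\dots,x_m$. Using Lemma~\ref{lemma: sample}, choose $\lceil25La/t\rceil$ of them so that no vertex of $G$ is adjacent to more than $6L$ chosen vertices. Let $\cQ_{m+1}$ consist of the paths to the chosen vertices given by the proposition. Their union has at most $a/(50\lambda)+26La/t\le a/(32\lambda)$ arcs, so~\ref{T1} holds. Conditions~\ref{T2} and~\ref{T3} hold by the choice of $A$, $B$, and the ends.
\end{proof}

Whether or not $m+1$ is opening, we now have a family $\cQ_i$ with $i\le m+1$ and $a_{i-1}=a$. By~\ref{T1}, the number of its ends with at least $t/2$ neighbors in $A_m$ is at most
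\[\frac{6L|A_m|}{t/2}<\frac{24La}{t}<|\cQ_i|.\]
Let $x_{m+1}$ be one of the other ends. It differs from $x_0,\dots,x_m$, because each of these has at least $t$ neighbors in $A_m$. We have thus extended the tower. The extension replaces the entry $\infty$ of the signature by a finite number, contradicting minimality. This proves Theorem~\ref{theo: local}, assuming Proposition~\ref{prop: forest}.

\section{Reaching many vertices with few arcs: proof of Proposition~\ref{prop: forest}}\label{section: forest}

Fix $\phi$, $A$, and $B$ as in the proposition, and put
\[\sigma=\frac{w}{200L}\ge2,\qquad M=\frac{w|A|}{10^4\lambda L}\ge w.\]

\subsection{Choosing the forest}

A \emph{scaffold} is a pair $(F,H)$ of sets of arcs with the following properties.
\begin{enumerate}[label=\textup{(S\arabic*)},itemsep=3pt]
\item The arcs of $F$ form vertex-disjoint trees, one rooted at each vertex of $A$ and directed away from it. A tree may consist of its root alone. No arc of $F$ is in $B$, and no two arcs of $F$ clash.
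\item Every arc of $H$ has its tail in $V(F)$, the union of the vertex sets of these trees. It is not in $B$ and is not obstructed by an arc of $F$.
\item Every vertex is the head of at most two arcs of $H$. If there are two, then their tails lie in different trees.
\end{enumerate}
Let $\operatorname{cl}(H)$ be the number of unordered clashing pairs in $H$. The \emph{value} of the scaffold is
\[|H|-\frac{\operatorname{cl}(H)}{\sigma}-\sigma|F|.\]
Among the scaffolds with $|H|\le2M$, fix one of maximum value. The scaffold with no arcs has value zero, so
\begin{equation}\label{eq: F small}
|F|\le|H|/\sigma\le2M/\sigma=|A|/(25\lambda).
\end{equation}
If $|H|\ge M$, then the proposition holds with $Y$ the set of heads of arcs of $H$. For the rest of the section we assume that $|H|<M$, and we seek a contradiction.

Call a move \emph{open} if it is not in $B$ and is not obstructed by an arc of $F$. An open move clashes with no arc of $F$, and the head of an open arc lies outside $V(F)$. A move is \emph{good} if it is open and clashes with at most $\sigma/2$ arcs of $H$. Otherwise it is \emph{bad}. Let $\beta(x)$ be the number of bad moves at $x$, and let $b=\sum_x\beta(x)$. Each arc of $H$ clashes with at most $\Delta$ moves, so~\eqref{eq: F small} gives
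\begin{equation}\label{eq: bad}
b\le|B|+2\Delta|F|+\frac{2\Delta|H|}{\sigma}\le|B|+800\lambda L|H|.
\end{equation}

A \emph{branch} is a directed path of at most $2L$ arcs that starts in $V(F)$, whose arcs have distinct colors, and each of whose arcs is good or belongs to $H$. We allow branches of length zero. The \emph{colors} of a branch are those of its arcs, and its \emph{root} is the root of the tree in which it starts. All arcs of a branch are open. Hence the path in that tree from the root to the start of the branch, followed by the branch, is shiftable. We call it the \emph{full path} of the branch.

For $h\in A$, call a vertex \emph{$h$-saturated} if it is the head of two arcs of $H$, or of an arc of $H$ with tail in the tree rooted at $h$.

\begin{lemma}\label{lemma: saturated}
Let $Q$ be a branch with root $h$ and end $z$. Then fewer than $w/4$ good arcs lead from $z$ to vertices that are not $h$-saturated.
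\end{lemma}

\begin{proof}
Every arc of $H$ clashes with at most $\sigma$ other arcs of $H$, since otherwise deleting it would increase the value. Therefore each arc of $Q$ obstructs at most $\sigma+2\le2\sigma$ arcs of $H$.

Suppose the lemma fails. The arcs leaving $z$ have distinct colors. So, by~\eqref{eq: w large}, we can choose $\lceil w/5\rceil$ good arcs from $z$ whose heads are not $h$-saturated and whose colors do not occur on $Q$. Add the arcs of $Q$ to $F$, delete from $H$ all arcs that they obstruct, and add the chosen arcs to $H$. The result is a scaffold in which the second set has at most $M+w\le2M$ arcs. The chosen arcs are good and do not clash with each other, so each adds at least $1/2$ to the value. The value thus increases by at least
\[\frac{w}{10}-2L\cdot2\sigma-2L\cdot\sigma=\frac{w}{10}-\frac{3w}{100}>0,\]
a contradiction.
\end{proof}

\subsection{Robustly reachable vertices}

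The \emph{label} of a colored vertex is its color, and the label of a hole is the hole itself. Let $W_0$ consist of $A$ and all vertices that are heads of two arcs of $H$. Given $W_j$, form $W_{j+1}$ by adding every vertex $x$ for which the tails of the good arcs from $W_j$ to $x$ have more than $4L$ distinct labels. Put $W=W_L$. The vertices of $W\setminus A$ are colored and lie outside $V(F)$.

\begin{lemma}\label{lemma: branch}
Let $x\in W$. Let $S$ be a set of at most $3L$ labels that contains at most one hole and does not contain the label of $x$. Then some branch with at most $L+1$ arcs ends at $x$ and has its root and all its colors outside $S$.
\end{lemma}

\begin{proof}
We prove by induction on $j\le L$ that, for $x\in W_j$, the conclusion holds with at most $j+1$ arcs and under the weaker size condition $|S|\le4L-j$. If $x\in A$, take the branch of length zero. If $x\in W_0\setminus A$, then one of the two arcs of $H$ into $x$ has its root outside $S$. If $x\in W_{j+1}\setminus W_j$, choose a good arc $y\to x$ such that $y\in W_j$ and the label of $y$ is not in $S$. Apply the induction hypothesis to $y$ and $S\cup\{\phi(x)\}$, and append this arc.
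\end{proof}

For $x\in W$, let $e(x)$ be the number of good moves $(x,c)$ with $|N_c(x)|\ge3$, and put
\[D(x)=w_x+1+e(x)+\beta(x).\]
Let $R$ be the set of heads of good arcs with tail in $W$.

\begin{lemma}\label{lemma: degrees}
The following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{deg a} Every $x\in W$ is the tail of at least $D(x)-3\beta(x)$ good arcs.
\item\label{deg b} Every $x\in W\setminus A$ is the tail of fewer than $w/2$ good arcs with head outside $W_0$.
\item\label{deg c} We have $|R|\le3\lambda|H|+8b/w$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{deg a} Let $(x,c)$ be a good move. By Lemma~\ref{lemma: branch}, some branch ending at $x$ avoids the color $c$. Applying Lemma~\ref{lemma: shift}\ref{shift b} to its full path gives $N_c(x)\ne\emptyset$. There are at least $k-1-\beta(x)$ good moves at $x$. If $n_1$ of them are arcs, then
\[\deg(x)\ge2\big(k-1-\beta(x)\big)-n_1+e(x).\]
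Since $2k\ge\deg(x)+w_x+3$, we get $n_1\ge w_x+1+e(x)-2\beta(x)=D(x)-3\beta(x)$.

\ref{deg b} By Lemma~\ref{lemma: branch}, there are branches ending at $x$ with two different roots. A vertex outside $W_0$ is $h$-saturated for at most one $h$. Now apply Lemma~\ref{lemma: saturated} to both branches.

\ref{deg c} At most $8b/w$ vertices $z$ have $\beta(z)>w/8$. Consider any other $z\in R$, and take a good arc $y\to z$ with $y\in W$. Appending it to a branch from Lemma~\ref{lemma: branch} that ends at $y$ and avoids $\phi(z)$, we get a branch ending at $z$. At least $k-2L-\beta(z)$ good moves $(z,c)$ have a color not on this branch. Each has $N_c(z)\ne\emptyset$, by Lemma~\ref{lemma: shift}\ref{shift b}. Hence the number of good arcs leaving $z$ is at least
\[2\big(k-2L-\beta(z)\big)-\deg(z)\ge w-4L-w/4\ge0.74w.\]
By Lemma~\ref{lemma: saturated}, at least $w/3$ of them end at heads of arcs of $H$. At most $\Delta|H|$ arcs end there in total, so there are at most $3\lambda|H|$ such vertices $z$.
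\end{proof}

\subsection{A flow from the holes}

Given $f\colon W\to[0,1]$, let each $y\in W$ send the amount $f(y)/D(y)$ along each of its good outgoing arcs. For a vertex $u$ and a label $s$, let $\inn(u,s)$ be the amount that $u$ receives from vertices with label $s$. Define
\[\inn(u)=\sum_s\inn(u,s)\qquad\text{and}\qquad\inn^*(u)=\min_{|S|\le4L}\ \sum_{s\notin S}\inn(u,s),\]
where $S$ ranges over sets of labels. These quantities vanish outside $R$.

The functions $f$ satisfying $f(x)\le\inn^*(x)$ for all $x\in W\setminus A$ form a nonempty compact set. Fix one that maximizes $f(W)$. Increasing a value of $f$ decreases no value of $\inn^*$, so
\begin{equation}\label{eq: f}
f(x)=1\quad\text{for }x\in A,\qquad f(x)=\min\{1,\inn^*(x)\}\quad\text{for }x\in W\setminus A.
\end{equation}
The next lemma is the only place where we use the clique sizes.

\begin{lemma}\label{lemma: capacity}
For every vertex $u$ and every label $s$, we have $\inn(u)\le1$ and $\inn(u,s)\le1/w$.
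\end{lemma}

\begin{proof}
We may assume that $u\in R$, so $u$ is colored and lies outside $V(F)$. We define \emph{chains} $X_0,\dots,X_j$, with $0\le j\le L$, as follows. Start with $X_0=\{u\}$. Given a chain $X_0,\dots,X_j$ of monochromatic sets with colors $c_0,\dots,c_j$, let $P_j$ be the set of all $y\in W$ such that
\[\text{the label of $y$ is not in }\{c_0,\dots,c_j\},\qquad(y,c_j)\text{ is good},\qquad N_{c_j}(y)\subseteq X_j.\]
Partition $P_j$ into \emph{parts} according to labels, and call a part \emph{large} if it has at least two vertices. A large part consists of colored vertices of one color. If $j<L$, then the chain may be extended by taking any large part as $X_{j+1}$. The \emph{weight} of the chain is
\[\kappa_j=\sum_{y\in P_j}\frac{f(y)}{D(y)}.\]
The set $P_0$ contains the tail of every good arc from $W$ to $u$, so $\inn(u)\le\kappa_0$.

\begin{claim}\label{claim: adjacent}
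Let $X_0,\dots,X_j$ be a chain. Let $Q$ and $Q'$ be branches with ends $y$ and $y'$, with different roots, with no color in common, and with none of the colors $c_0,\dots,c_j$. Suppose that $(y,c_j)$ and $(y',c_j)$ are open moves and that $N_{c_j}(y)\cup N_{c_j}(y')\subseteq X_j$. Then $y$ and $y'$ are adjacent.
\end{claim}

\begin{proof}
Suppose not. Consider the following moves:
\begin{itemize}\item the arcs of the full paths of $Q$ and $Q'$;
\item the moves $(y,c_j)$ and $(y',c_j)$;
\item the moves $(x,c_{i-1})$ for $1\le i\le j$ and $x\in X_i$.
\end{itemize}
The two full paths use different trees. Outside $V(F)$, the two paths and the sets $X_0,\dots,X_j$ have pairwise disjoint sets of colors, and each $X_i$ is disjoint from $V(F)$. So these moves are at distinct vertices, none of which is $u$.

Every listed move is either an arc of $F$ or open, so no clash involves an arc of $F$. Two other listed moves of the same color are either at $y$ and $y'$ or at two vertices of one independent set $X_i$. Hence no two listed moves clash.

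Finally, for each listed move $(x,c)$, every vertex of $N_c(x)$ is moved or equals $u$. By Lemma~\ref{lemma: recolor}, we may perform all these moves and uncolor $u$. This colors two holes and creates only one, contradicting the optimality of $\phi$.
\end{proof}

\begin{claim}\label{claim: multipartite}
For every chain, vertices in different parts of $P_j$ are adjacent, and $|P_j|\le2\Delta$.
\end{claim}

\begin{proof}
Let $y$ and $y'$ lie in different parts. By Lemma~\ref{lemma: branch}, there is a branch $Q$ ending at $y$ that avoids $c_0,\dots,c_j$ and the label of $y'$. By the same lemma, there is a branch $Q'$ ending at $y'$ that avoids $c_0,\dots,c_j$, the colors of $Q$, and the root of $Q$. This last set has at most $2L+3\le3L$ labels. Claim~\ref{claim: adjacent} now shows that $y$ and $y'$ are adjacent.

We turn to the size of $P_j$. As shown in the proof of Lemma~\ref{lemma: degrees}\ref{deg a}, every $y\in P_0$ has $N_{c_0}(y)\ne\emptyset$, so $P_0\subseteq N(u)$. Let $j\ge1$, and pick $x\in X_j$.

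If $x\notin W_0$, then the tails of the good arcs from $W$ to $x$ have more than $4L$ labels. Those with a label other than $c_0,\dots,c_j$ lie in $P_j$, so $P_j$ has at least two parts. It is therefore contained in the union of two neighborhoods.

If $x\in W_0$, take an arc $z\to x$ of $H$, with $z$ in the tree rooted at $h$. For each $y\in P_j\setminus\{h\}$, Lemma~\ref{lemma: branch} gives a branch ending at $y$ that avoids $h,c_0,\dots,c_j$. Apply Claim~\ref{claim: adjacent} to this branch and the branch of length zero at $z$. We obtain $P_j\subseteq N(z)\cup\{h\}$.
\end{proof}

For a chain with $j<L$ and a large part $X$ of $P_j$, let $\kappa(X)$ denote the weight of the chain extended by $X$.

\begin{claim}\label{claim: doubling}
Let $j<L$. Every large part $X$ of $P_j$ satisfies $\kappa(X)\ge f(X)$. If $\kappa_j>1$, then some large part satisfies $\kappa(X)\ge2\kappa_j$.
\end{claim}

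\begin{proof}
Let $X$ be a large part, of color $c$. The set $P_{j+1}$ of the extended chain contains two disjoint types of vertices.
\begin{itemize}[itemsep=3pt]
\item It contains the tails of all good arcs from $W$ to $X$, except those with a label in $\{c_0,\dots,c_j\}$. Each such tail has exactly one neighbor of color $c$. Together they contribute at least $\sum_{x\in X}\inn^*(x)\ge f(X)$ to $\kappa(X)$.
\item It contains every $y\in P_j\setminus X$ such that $(y,c)$ is good and $|N_c(y)|\le2$. Indeed, $X\subseteq N_c(y)$ by Claim~\ref{claim: multipartite}, so $N_c(y)=X$ and this set has exactly two vertices.
\end{itemize}
In particular, $\kappa(X)\ge f(X)$.

Suppose that $P_j$ has $p$ singleton parts and $q$ large parts. Each $y\in P_j$ lies in a clique meeting all parts, so $w_y\ge p+q$. Moreover, $y$ is of the second type for at least $q-1-e(y)-\beta(y)$ large parts. Using $f\le1$ on the singleton parts, we obtain
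\begin{align*}
p+\sum_{X\text{ large}}\kappa(X)
&\ge f(P_j)+\sum_{y\in P_j}\frac{f(y)}{D(y)}\big(q-1-e(y)-\beta(y)\big)\\
&=\sum_{y\in P_j}\frac{f(y)}{D(y)}(w_y+q)\ \ge\ (p+2q)\kappa_j.
\end{align*}
Now let $\kappa_j>1$. Then $P_j\ne\emptyset$, so this inequality forces $q\ge1$. It also shows that the average of $\kappa(X)$ over the large parts is at least $2\kappa_j$.
\end{proof}

By Claim~\ref{claim: multipartite}, every chain has weight at most $2\Delta\le2^{L-1}$. If a chain with $j\le1$ had weight greater than $1$, then repeated use of Claim~\ref{claim: doubling} would give a chain with $\kappa_L>2^{L-1}$. So all chains with $j\le1$ have weight at most $1$.

It follows that $\inn(u)\le\kappa_0\le1$. It also follows that $f(X)\le1$ for every part $X$ of $P_0$: this is trivial for singletons, and $f(X)\le\kappa(X)\le1$ for large parts. Since $D(y)\ge w$ for all $y\in W$, we get $\inn(u,s)\le1/w$.
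\end{proof}

By Lemma~\ref{lemma: capacity} and~\eqref{eq: f}, we have
\begin{equation}\label{eq: conservation}
f(x)=\inn^*(x)\quad\text{for }x\in W\setminus A,\qquad\inn(u)\le\inn^*(u)+\frac{4L}{w}\quad\text{for }u\in R.
\end{equation}
Thus the flow is nearly conserved on $W\setminus A$. We next show that little of it leaves $W$.

\begin{lemma}\label{lemma: leak}
We have $\sum_{u\notin W}\inn^*(u)\le|R|/w$.
\end{lemma}

\begin{proof}
Put $\mu_j=\sum_{u\notin W_j}\inn^*(u)$. Then $\mu_0\le|R|$ by Lemma~\ref{lemma: capacity}. Let $1\le j\le L$ and $u\notin W_j$. The tails of the good arcs from $W_{j-1}$ to $u$ have at most $4L$ labels. Hence $\inn^*(u)$ is at most the amount that $u$ receives from $W\setminus W_{j-1}$. By Lemma~\ref{lemma: degrees}\ref{deg b}, each $y\in W\setminus W_{j-1}$ sends at most $f(y)/2$ to vertices outside $W_0$. Using~\eqref{eq: conservation}, we conclude that
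\[\mu_j\le\tfrac12f(W\setminus W_{j-1})\le\tfrac12\mu_{j-1}.\]
Therefore $\mu_L\le2^{-L}|R|\le|R|/w$.
\end{proof}

It remains to count the total flow in two ways. By Lemma~\ref{lemma: degrees}\ref{deg a}, each $y\in W$ sends at least $f(y)-3\beta(y)/w$, so
\[\sum_u\inn(u)\ge f(W)-\frac{3b}{w}.\]
The vertices of $A$ are holes and receive nothing, while $f(A)=|A|$. So~\eqref{eq: conservation} and Lemma~\ref{lemma: leak} give
\[\sum_u\inn(u)\le f(W)-|A|+\frac{|R|}{w}+\frac{4L|R|}{w}.\]
Combining these bounds with Lemma~\ref{lemma: degrees}\ref{deg c}, \eqref{eq: w large}, and~\eqref{eq: bad}, we get
\[w|A|\le3b+5L|R|\le4b+15\lambda L|H|\le4|B|+3215\lambda L|H|.\]
However, $4|B|\le w|A|/2$ by assumption, and $3215\lambda L|H|<3215\lambda LM<w|A|/2$. This contradiction completes the proof of Proposition~\ref{prop: forest}, and hence of Theorems~\ref{theo: local} and~\ref{theo: main}.

\section{Concluding remarks}\label{section: concluding}

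Our argument stops short of Conjecture~\ref{conj: reed}. When $w\le\omega$, the partial coloring uses at most one color more than the conjectured bound. The rest of the error consists of the $t$ colors spent on the holes. The logarithm in $t$ enters in two places: extending the forest may require a branch of logarithmic length, and Lemma~\ref{lemma: sample} keeps logarithmically many ends in a neighborhood. We do not see a reason for either loss to be necessary.

\begin{question}
For each $\varepsilon>0$, is there a constant $C_\varepsilon$ such that $\chi(G)\le(\Delta+\omega)/2+C_\varepsilon$ whenever $\omega\ge\varepsilon\Delta$?
\end{question}

The factor $(\Delta/\omega)^2$ has a different source. A vertex is only guaranteed about $\omega$ outgoing arcs, whereas protecting one arc may forbid $2\Delta$ moves and one hole may be adjacent to $\Delta$ vertices. For this reason, the method as it stands does not give a logarithmic error when $\omega=o(\Delta)$.

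The list coloring analogue of Conjecture~\ref{conj: reed} is also expected to hold (see~\cite{KP}). Our proof colors the holes from a separate palette of $t$ colors available to every vertex, and an arbitrary list assignment provides no such palette.

\begin{question}
Does Theorem~\ref{theo: main} hold for the list chromatic number?
\end{question}

Finally, the fractional colorings in~\cite{Dhawan} come with efficient sampling algorithms. Our proof relies on an optimal partial coloring and a lexicographically minimal tower, and we make no claim about finding the coloring in polynomial time.

\end{document}
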